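\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.12in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
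\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\val}{\operatorname{val}}

\title[Quartic base change for $\GL_n$]
{Base Change and Automorphic Induction for $\GL_n$\\ along Quartic Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E/F$ be an extension of number fields of degree at most four, not necessarily normal. We prove that base change and automorphic induction along $E/F$ exist for $\GL_n$, for every $n$. The main case is a quartic extension with no intermediate field. We twist the geometric side of the Jacquet--Rallis trace formula by characters that are not automorphic, made from the Frobenius eigenvalues of a tetrahedral representation. An induction by Fourier transform shows that the twisted sum still vanishes when the automorphic kernel does, and its constant term is the Jacquet--Zagier trace formula over $E$. We deduce the strong Artin conjecture, over any number field, for solvable groups whose non-central chief factors have order at most four.
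\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and known results}
Let $E/F$ be a finite extension of number fields. Functoriality predicts that automorphic representations of general linear groups can be restricted from $F$ to $E$ and induced from $E$ to $F$. For cyclic extensions this is the theorem of Langlands \cite{L80} and Arthur--Clozel \cite{AC}; see also \cite{He12}. For quadratic extensions Jacquet and Ye \cite{JY} proposed a second approach, through a relative trace formula. Jacquet \cite{J03} obtained the smooth transfer for it by an induction on the rank in which each step is a Fourier transform. Mao and Wan \cite{MW} have recently used the same compatibility with Fourier transform to prove Offen's spherical transfer theorem locally.

These methods start from an automorphism of $E$ over $F$. Much less is known when there is none. Jacquet, Piatetski-Shapiro and Shalika \cite{JPSS} constructed non-normal cubic base change for $\GL_2$, and Mao and Rallis \cite{MR} treated that case with a relative trace formula. J.~Wang \cite{W} recently found a new case of base change and induction for quartic extensions with no intermediate field. It completes the strong Artin conjecture for solvable representations of dimension three.

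Passing to the Galois closure $K$ does not solve the problem. If $[E:F]=4$ and $\Gal(K/F)=A_4$, one can lift from $F$ to $K$ and descend to $E$. But at the places of $E$ that are inert in $K$, this determines the Satake parameters only up to cube roots of unity.

In this paper we construct both lifts along all quartic extensions, in every rank and over every number field. To our knowledge this is new.

\subsection{The Theorem}
Put $d=[E:F]$. Cuspidal representations are always taken to be unitary. Let $\pi$ and $\tau$ be cuspidal representations of $\GL_n(\A_F)$ and $\GL_n(\A_E)$. Restricting, respectively inducing, the local Langlands parameters \cite{HT} defines irreducible admissible representations
\[
\pi_E\ \text{ of }\ \GL_n(\A_E),\qquad I(\tau)\ \text{ of }\ \GL_{dn}(\A_F).
\]

\begin{theorem}\label{thm:main}
Let $E/F$ be an extension of number fields of degree $d\le4$, or one of odd degree $d$ whose Galois closure has dihedral Galois group of order $2d$. Let $n\ge1$.
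\begin{enumerate}
\item For every cuspidal $\pi$ on $\GL_n(\A_F)$ there is an isobaric automorphic representation of $\GL_n(\A_E)$ that agrees with $\pi_E$ above every finite place at which $E/F$ and $\pi$ are unramified.
\item For every cuspidal $\tau$ on $\GL_n(\A_E)$ there is an isobaric automorphic representation of $\GL_{dn}(\A_F)$ that agrees with $I(\tau)$ at every finite place above which $E/F$ and $\tau$ are unramified.
\end{enumerate}
\end{theorem}

No condition is imposed on $F$, $\pi$ or $\tau$. We make no assertion at the remaining places. The cubic case is needed for quartic extensions with group $S_4$, and the other dihedral cases come with it.

\begin{corollary}\label{cor:artin}
Let $K/F$ be a Galois extension of number fields whose group is solvable, with every chief factor either central or of order at most four. Then every irreducible complex representation of $\Gal(K/F)$ is attached, at almost all places, to a cuspidal representation over $F$.
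\end{corollary}

For example, a tensor product of any number of tetrahedral and octahedral representations is automorphic.

\subsection{The proof in outline}
Suppose that $\Gal(K/F)=A_4$, and lift this group to a two-dimensional representation $\sigma$. After a solvable base change we may write $\sigma_v=\chi_{1,v}\oplus\chi_{2,v}$ at every place. The characters $\chi_i=\bigotimes_v\chi_{i,v}$ of $\A_F^\times$ are not trivial on $F^\times$. We nevertheless use them as weights in the Jacquet--Rallis orbital integrals \cite{JR} of triples $(X,x,y)$, made of a matrix, a vector and a covector. Summing over the rational orbits gives a distribution $\Theta_n$.

For fixed $X$, the sum over $(x,y)$ is the Fourier expansion of the automorphic form attached to $\sigma$ over $F[X]$. The Langlands--Tunnell theorem therefore makes $\Theta_n$ invariant under Fourier transform in $(x,y)$. Alternating this with a descent from $n$ to $n-1$, we prove that $\Theta_n(f\otimes\varphi)=0$ whenever $f$ acts by zero on automorphic forms (Proposition~\ref{prop:vanish}).

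The form attached to $\sigma$ over $F[X]$ has a constant term when $F[X]$ contains $E$. In rank $4k$ we show that these constant terms add up to the Jacquet--Zagier trace formula \cite{JZ} for $\GL_k$ over $E$. Hence $I(\tau)$ occurs in the automorphic spectrum, for $\tau$ satisfying some local conditions. A converse theorem removes the conditions.

Several ideas are borrowed. The induction is modelled on \cite{J03}. In the Jacquet--Rallis setting, partial Fourier transforms were introduced by W.~Zhang \cite{Zh}, and the Weil representation was used in this way by Beuzart-Plessis \cite{BP}. Substituting Satake parameters for a character in local integrals is the idea behind Ikeda's lift \cite{Ik}. Detecting a lift through a pole is Langlands' proposal \cite{L04}, carried out for dihedral forms by Venkatesh \cite{Ve}. The passage from $A_4$ to $S_4$ follows Tunnell \cite{Tu}.

\subsection{Organization}
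Section~\ref{sec:setup} sets up the characters $\chi_i$ and two summation formulas. Section~\ref{sec:sums} proves the vanishing statement for $\Theta_n$. Section~\ref{sec:const} extracts the constant term, and Section~\ref{sec:compare} expands it over $E$. Section~\ref{sec:induce} deduces automorphic induction under local conditions. Section~\ref{sec:converse} contains the converse theorem, and Section~\ref{sec:proof} the proofs of the main results.

\section{Notation and summation formulas}\label{sec:setup}

\subsection{Conventions}
Write $\A=\A_F$ and fix a nontrivial character $\psi$ of $F\backslash\A$. Put $G_n=\GL_n$. Let $V_n$ and $V_n^*$ be the spaces of column and row vectors, with last basis vectors $e$ and $e^*$. The stabilizer of $(e,e^*)$ is $G_{n-1}$.

For a smooth affine variety $Y$, let $\cS(Y(\A))$ be the Schwartz space. At infinity this means that all algebraic derivatives are bounded. In speaking of pure tensors we treat the archimedean places as one place. For $f\in\cS(G_n(\A))$ put
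\[
K_f(g,g')=\sum_{\gamma\in G_n(F)}f(g^{-1}\gamma g').
\]

By the classification of generic unitary representations, the local components of $\pi_E$ and $I(\tau)$ are generic and unitary. Their central characters are automorphic. For $\pi$ and $\tau$ of any ranks,
\begin{equation}\label{eq:adj}
L(s,\pi_E\times\tau)=L(s,\pi\times I(\tau)),
\end{equation}
and the global $\varepsilon$-factors agree. We use freely that almost all Satake parameters of an isobaric representation determine its cuspidal summands \cite{JS}.

\subsection{The characters}
Let $\sigma\colon\Gal(\bar F/F)\to\GL_2(\C)$ have finite solvable image. Until the end of Section~\ref{sec:induce} we assume:
\begin{equation}\tag{H}
\text{$F$ is totally complex, and $\sigma$ is unramified at every finite place.}
\end{equation}
At each place write $\sigma_v=\chi_{1,v}\oplus\chi_{2,v}$, in either order. This defines unitary characters $\chi_1,\chi_2$ of $\A^\times$. Their product $\det\sigma$ is trivial on $F^\times$. Put $\kappa=\chi_1/\chi_2$.

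\subsection{Summation formulas}
Let $B$ be an \'etale $F$-algebra. Put $\chi_{i,B}=\chi_i\circ N_{B/F}$ and $\psi_B=\psi\circ\Tr_{B/F}$. For $\varphi\in\cS(\A_B^2)$ define
\begin{align*}
\hat\varphi(x,y)&=\int\varphi(x',y')\,\psi_B(xy'+x'y)\,dx'\,dy',\\
\theta_B(\varphi)&=\sum_{t\in B^\times}\int_{\A_B^\times}\varphi(a,t/a)\,\chi_{1,B}(a)\,\chi_{2,B}(t/a)\,d^\times a,
\end{align*}
with self-dual additive measure.

\begin{lemma}\label{lem:voronoi}
We have $\theta_B(\varphi)=\theta_B(\hat\varphi)$ in each of the following cases.
\begin{enumerate}
\item $\sigma$ is irreducible over every field factor of $B$.
\item $\varphi=\varphi_u\otimes\varphi^u$ for a finite place $u$ of $F$, and both $\varphi_u$ and $\hat\varphi_u$ are supported in $(B_u^\times)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r$ be the Weil representation of $\SL_2(\A_B)$ for the form $xy$. The unipotent element $n(b)$ acts by multiplication by $\psi_B(bxy)$, and the Weyl element acts by $\varphi\mapsto\hat\varphi$. By \cite[\S\S3, 6]{JL} there is an equivariant map $\varphi\mapsto W_\varphi$ to the Whittaker model of $\Ind(\chi_{1,B},\chi_{2,B})$ such that $W_\varphi(\diag(t,1))$ is the $t$-th term of $\theta_B(\varphi)$.

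This representation is automorphic. Over a field factor of $B$ on which $\sigma$ is irreducible it is cuspidal, by \cite{L80,Tu} and \cite[\S12]{JL}. Over the other factors it is realized by Eisenstein series. Let $\cA(\varphi)$ be the value at the identity of the automorphic form with Whittaker function $W_\varphi$. The functional $\cA$ is continuous and $\SL_2(B)$-invariant, so $\cA(\varphi)=\cA(\hat\varphi)$.

Expand $b\mapsto\cA(r(n(b))\varphi)$ in a Fourier series on $B\backslash\A_B$. The coefficients indexed by $t\in B^\times$ add up to $\theta_B(\varphi)$. In case (1) the others vanish by cuspidality. In case (2) they vanish because, for $t\notin B^\times$, the average of $\psi_B(b(xy-t))\varphi_u(x,y)$ over a large compact open subgroup of $B_u$ is zero. The same applies to $\hat\varphi$.
\end{proof}

Put $\varphi^+(x)=\int\varphi(x,y)\,dy$ and $\varphi^-(y)=\int\varphi(x,y)\,dx$. Let $Z(\,\cdot\,,\nu,s)$ denote Tate's zeta integral.

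\begin{lemma}\label{lem:poisson}
Suppose that $B$ is a field, that $\chi_{1,B}$ and $\chi_{2,B}$ are trivial on $B^\times$, and that $\nu=\chi_{1,B}/\chi_{2,B}$ is nontrivial. If $\varphi(x,0)=\varphi(0,y)=0$ for all $x,y$, then
\[
\theta_B(\varphi)=\theta_B(\hat\varphi)+Z(\varphi^+,\nu,1)+Z(\varphi^-,\nu^{-1},1).
\]
\end{lemma}

\begin{proof}
Here $\theta_B(\varphi)=\int_{B^\times\backslash\A_B^\times}\sum_{x,y\in B^\times}\varphi(ax,y/a)\nu(a)\,d^\times a$. Restrict to $R^{-1}\le|a|\le R$, apply Poisson summation on $B^2$, and let $R\to\infty$. The origin contributes nothing, since $\nu$ is nontrivial of finite order. The two axes contribute $Z(\hat\varphi(0,\cdot),\nu^{-1},0)$ and $Z(\hat\varphi(\cdot,0),\nu,0)$. Now apply Tate's functional equation.
\end{proof}

\section{Twisted Jacquet--Rallis sums}\label{sec:sums}

\subsection{Definition}
Let $G_n$ act on $\X_n=G_n\times V_n\times V_n^*$ by $g\cdot(X,x,y)=(gXg^{-1},gx,yg^{-1})$. Put
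\[
\Delta^+=\det(x,Xx,\dots,X^{n-1}x),\qquad \Delta^-=\det(y;\,yX;\,\dots;\,yX^{n-1}).
\]
A triple is \emph{regular} if $\Delta^+\Delta^-\ne0$. It is \emph{strongly regular} if moreover $X$ has distinct eigenvalues. Regular triples have trivial stabilizer. Put $\varkappa=\chi_1(\Delta^+)\chi_2(\Delta^-)$, so that $\varkappa(g\cdot\zeta)=\kappa(\det g)\varkappa(\zeta)$. For $\Phi\in\cS(\X_n(\A))$ define
\[
\Theta_n(\Phi)=\sum_\zeta\int_{G_n(\A)}(\Phi\varkappa)(g\cdot\zeta)\,dg,
\]
where $\zeta$ runs over the regular $G_n(F)$-orbits in $\X_n(F)$. For $n=0$ the space $\X_0$ is a point, counted as strongly regular, and $\Theta_0(\Phi)=\Phi$.

Use the entries of $X,x,y$ and $\det X^{-1}$ as coordinates $\zeta_j$, and put $\|\zeta\|=\prod_v\max_j(1,|\zeta_j|_v)$. Define $\|g\|$ in the same way.

\begin{lemma}\label{lem:conv}
For large $M$, we have $\sum_\zeta\int|\Phi(g\cdot\zeta)|\,dg\ll\sup_{\zeta'}\|\zeta'\|^M|\Phi(\zeta')|$.
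\end{lemma}

\begin{proof}
Choose $\zeta$ in its orbit so that $(x,Xx,\dots,X^{n-1}x)$ is the identity matrix. The coordinates of $\zeta$ and the entries of $g$ are then polynomials in the coordinates of $\zeta'=g\cdot\zeta$. Also $\det g^{-1}=\Delta^-(\zeta')/\Delta^-(\zeta)$, and $\Delta^-(\zeta)\in F^\times$ has the same height as its inverse. So $\|g\|\,\|\zeta\|$ is bounded by a power of $\|\zeta'\|$. The lemma follows, since $\int\|g\|^{-M}dg$ and $\sum_\zeta\|\zeta\|^{-M}$ converge for large $M$.
\end{proof}

\subsection{Fourier transform}
Put
\[
\hat\Phi(X,x,y)=\int\Phi(X,b,c)\,\psi(yb+cx)\,db\,dc.
\]
This transform commutes with the action of $G_n$.

Let $X\in G_n(F)$ have distinct eigenvalues, and put $B=F[X]$. Choose a generator $x_X$ of the $B$-module $V_n$. It identifies $V_n$ with $B$, and the trace form then identifies $V_n^*$ with $B$. The regular orbits over $X$ are represented by $(X,1,t)$ with $t\in B^\times$. Their total contribution to $\Theta_n(\Phi)$ is
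\begin{equation}\label{eq:fibre}
\Theta_X(\Phi)=\epsilon(X)\int_{G_n(\A)/\A_B^\times}\kappa(\det g)\,\theta_B(\Phi_{X,g})\,dg,
\end{equation}
where $\epsilon(X)=\varkappa(X,1,1)$ and $\Phi_{X,g}(x,y)=\Phi(g\cdot(X,x,y))$.

Fix a finite place $u$. Lemma~\ref{lem:voronoi}(2) gives the following.

\begin{proposition}\label{prop:fourier}
Let $\Phi=\Phi_u\otimes\Phi^u$. If $\Phi_u$ and $\hat\Phi_u$ are supported on strongly regular triples, then $\Theta_n(\Phi)=\Theta_n(\hat\Phi)$.\qed
\end{proposition}

\subsection{Lowering the rank}
For $(A,b,c)\in\X_{n-1}$ and $\delta\ne0$ put
\[
[A,b,c,\delta]=\begin{pmatrix}1&b\\0&1\end{pmatrix}\begin{pmatrix}A&0\\0&\delta\end{pmatrix}\begin{pmatrix}1&0\\c&1\end{pmatrix}
=\begin{pmatrix}A+\delta bc&\delta b\\ \delta c&\delta\end{pmatrix}.
\]
Conjugation by $G_{n-1}$ induces the given action on $\X_{n-1}$. Every triple with $yx\ne0$ and $yXx\ne0$ has the form $g\cdot([A,b,c,\delta],qe,e^*)$. Here $q$ and $\delta$ are unique, and $g$ is unique modulo $G_{n-1}$. Define, locally or globally,
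\[
\Phi_{g,q,\delta}(A,b,c)=\Phi\bigl(g\cdot([A,b,c,\delta],qe,e^*)\bigr).
\]
At $([A,b,c,\delta],qe,e^*)$, column and row operations give
\[
\Delta^+=q^n(-\delta)^{n-1}\Delta^+(A,b),\qquad \Delta^-=(-\delta)^{n-1}\Delta^-(A,c).
\]
For rational $\delta$ the factor $(-\delta)^{n-1}$ disappears from $\varkappa$, because $\chi_1\chi_2$ is trivial on $F^\times$. So if $\Phi_u$ is supported where $yx\ne0$ and $yXx\ne0$, then
\begin{equation}\label{eq:descent}
\Theta_n(\Phi)=\sum_{q\in F^\times}\chi_1(q)^n\int_{G_n(\A)/G_{n-1}(\A)}\kappa(\det g)\sum_{\delta\in F^\times}\Theta_{n-1}(\Phi_{g,q,\delta})\,dg.
\end{equation}
It is essential that the sum over $\delta$ carries no weight.

\subsection{Good functions}
We now arrange that no degenerate orbit is met when Proposition~\ref{prop:fourier} and \eqref{eq:descent} are applied in turn.

\begin{definition}
Every function on $\X_0$ is \emph{good}. For $n\ge1$, a function $\Phi\in C_c^\infty(\X_n(F_u))$ is \emph{good} if:
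\begin{enumerate}
\item it is supported on strongly regular triples with $yx\ne0$ and $yXx\ne0$;
\item for all $g\in G_n(F_u)$ and $q,\delta\in F_u^\times$, the function $\Phi_{g,q,\delta}$ is supported on strongly regular triples and its Fourier transform is good.
\end{enumerate}
\end{definition}

Goodness is preserved by the action of $G_n(F_u)$, by scaling $x$ or $y$, and by multiplication by a locally constant function of $yx$.

Put $\X_0^\circ=\X_0$. Let $\X_n^\circ\subset\X_n(F_u)$ be the set of strongly regular triples $g\cdot([A,b,c,\delta],qe,e^*)$ with $(A,b,c)\in\X_{n-1}^\circ$. By induction it is open, dense, and stable under $G_n(F_u)$ and under scaling $x$ or $y$. Call a set of functions \emph{bounded} if its members are uniformly locally constant and supported in one compact subset of $\X_n^\circ$.

\begin{lemma}\label{lem:good}
Given a bounded set, there is $R$ such that $\alpha(X,x,y)\psi_u(\lambda\Tr X)$ is good for all $\alpha$ in the set and all $\lambda\in F_u$ with $|\lambda|\ge R$.
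\end{lemma}

\begin{proof}
We use induction on $n$. The function $\alpha_{g,q,\delta}$ vanishes unless $q$ and $\delta$ lie in a fixed compact subset of $F_u^\times$ and $g$ lies in a fixed compact set modulo $G_{n-1}(F_u)$. We may take $g$ in that compact set. The functions $\alpha_{g,q,\delta}$ then form a bounded set on $\X_{n-1}$.

We have $\Tr[A,b,c,\delta]=\Tr A+\delta+\delta\,cb$. Complete the square in $(b,c)$. For $|\lambda|$ large, the Fourier transform of $\alpha_{g,q,\delta}(A,b,c)\psi_u(\lambda\delta\,cb)$ is exactly
\[
|\lambda\delta|^{1-n}\,\psi_u\Bigl(-\frac{yx}{\lambda\delta}\Bigr)\,\alpha_{g,q,\delta}\Bigl(A,-\frac{x}{\lambda\delta},-\frac{y}{\lambda\delta}\Bigr).
\]
Its product with $\psi_u(\lambda\Tr A)$ is good, by induction and the remarks after the definition.
\end{proof}

\subsection{The vanishing statement}
The sum over $\delta$ in \eqref{eq:descent} is infinite, so we work with families. The \emph{level} $\ell(\Phi)$ is the least positive integer $m$ with the following property. On the support of $\Phi$ the finite parts of the coordinates lie in $m^{-1}\widehat\cO_F$, and $\Phi$ depends on them only modulo $m\widehat\cO_F$. A countable family $(\Phi_i)$ is \emph{summable} if
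\[
\sum_i\ell(\Phi_i)^M\sup_\zeta\|\zeta\|^M|D\Phi_i(\zeta)|<\infty
\]
for every $M$ and every algebraic differential operator $D$ at infinity.

Fourier transform preserves summability, since it increases levels and seminorms at most by powers of the level. If $(\Phi_i)$ is summable and $g,q$ are fixed, then $(\Phi_{i,g,q,\delta})_{i,\delta}$ is summable. Indeed, the map $(A,b,c)\mapsto[A,b,c,\delta]$ and its inverse are polynomial in the coordinates and $\delta^{\pm1}$, so the level of $\Phi_{i,g,q,\delta}$ is bounded by a power of $\ell(\Phi_i)\|\delta\|$. As $\delta$ is an entry of $[A,b,c,\delta]$, the seminorms decrease faster than any power of the height $\|\delta\|$.

\begin{proposition}\label{prop:vanish}
Let $(\Phi_i)$ be a summable family in $\cS(\X_n(\A))$, with $\Phi_i=\Phi_{i,u}\otimes\Phi_i^u$ and $\Phi_{i,u}$ good. Suppose that
\begin{equation}\label{eq:kernel}
\sum_i\sum_{X\in G_n(F)}\Phi_i(h_1Xh_2,\;h_2^{-1}x,\;yh_1^{-1})=0
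\end{equation}
for all $h_1,h_2\in G_n(\A)$, $x\in V_n(F)$ and $y\in V_n^*(F)$. Then $\sum_i\Theta_n(\Phi_i)=0$.
\end{proposition}

\begin{proof}
For $n=0$ the hypothesis is the conclusion. Let $n\ge1$, and fix $g\in G_n(\A)$ and $q\in F^\times$. By \eqref{eq:descent}, Lemma~\ref{lem:conv} and Proposition~\ref{prop:fourier}, it suffices to show that
\[
\sum_{i,\delta}\Theta_{n-1}\bigl(\widehat{\Phi_{i,g,q,\delta}}\bigr)=0.
\]
This family is summable and good at $u$. By induction we need only check \eqref{eq:kernel} for it.

For $h_1,h_2\in G_{n-1}(\A)$ and adelic vectors $b_0,c_0$, put
\[
p=\begin{pmatrix}h_1&h_1b_0\\0&1\end{pmatrix},\qquad \bar p=\begin{pmatrix}h_2&0\\c_0h_2&1\end{pmatrix}.
\]
Then $e^*p=e^*$, $\bar pe=e$, and
\[
p\,[A,b,c,\delta]\,\bar p=[h_1Ah_2,\;h_1(b+b_0),\;(c+c_0)h_2,\;\delta].
\]
Apply \eqref{eq:kernel} to $gp$, $\bar pg^{-1}$, $qe$ and $e^*$. Matrices $X$ with $X_{nn}=0$ do not contribute, by goodness. We obtain
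\[
\sum_{i,\delta}\ \sum_{(A,b,c)\in\X_{n-1}(F)}\Phi_{i,g,q,\delta}\bigl(h_1Ah_2,\;h_1(b+b_0),\;(c+c_0)h_2\bigr)=0.
\]
Multiply by $\psi(yb_0+c_0x)$ with $x,y$ rational, and integrate over $b_0,c_0$ modulo rational points. Up to the factor $|\det h_1h_2|^{-1}$, the result is \eqref{eq:kernel} for the Fourier transforms.
\end{proof}

In particular $\Theta_n(f\otimes\varphi)=0$ if $K_f=0$ and $f_u\otimes\varphi_u$ is good. The same holds when $f$ is a finite sum of pure tensors, each good in this sense.

\section{The constant term}\label{sec:const}

\subsection{The field $E$}
Assume now that the projective image $\Gamma=\Gal(K/F)$ of $\sigma$ is $A_4$, or is dihedral of order $2d$ with $d\ge3$ odd. Let $C\subset\Gamma$ have order $3$ in the first case and order $2$ in the second. Put $E=K^C$, so that $d=4$ in the first case. The group $C$ is its own normalizer. A nontrivial element of $\Gamma$ fixes at most one point of $\Gamma/C$. Over $E$ we have $\sigma=\mu_1\oplus\mu_2$, and the character $\omega=\mu_1/\mu_2$ defines $K/E$.

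Let $m_v$ be the order of Frobenius at $v$ in $\Gamma$, with $m_v=1$ at infinity. It is also the order of $\kappa_v$. A place $w\mid v$ of $E$ is \emph{ordinary} if $[E_w:F_v]=m_v$, and \emph{special} otherwise. There is at most one special $w$ above $v$. For it, $E_w=F_v$ and $m_v=|C|$. At an ordinary $w$, the representation $\sigma_w$ is scalar and $\kappa_v$ defines $E_w/F_v$.

If there is a special $w\mid v$, order the two characters so that $\chi_{i,v}=\mu_{i,w}$. Then
\begin{equation}\label{eq:norm}
\chi_i\circ N_{E/F}=\mu_i,\qquad \kappa\circ N_{E/F}=\omega.
\end{equation}

Fix $k\ge2$ prime to $|C|$, and put $N=dk$ and $G=G_N$. Identify $V=V_N$ with $E^k$ by means of an $F$-basis of $E$. Put $H=\Res_{E/F}\GL_k\subset G$.

Choose distinct finite places $u,u',u''$ of $F$. We take $u$ and $u''$ split completely in $K$. We take $u'$ split completely if $\Gamma=A_4$, and inert in $E$ otherwise. Consider the following conditions on pure tensors $f\in\cS(G(\A))$ and $\varphi\in\cS(V(\A)\times V^*(\A))$.
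\begin{enumerate}
\item[(a)] $f_u\otimes\varphi_u$ is good.
\item[(b)] $f_{u'}$ is supported on matrices that have distinct eigenvalues and are conjugate to elliptic elements of $H(F_{u'})$.
\item[(c)] $f_{u''}$ lies in the Bernstein component of a supercuspidal representation of the Levi subgroup $H(F_{u''})$.
\end{enumerate}

\begin{lemma}\label{lem:dichotomy}
Suppose that the conjugacy class of $X\in G(F)$ meets the support of $f_{u'}$, and put $B=F[X]$. Either $\sigma$ is irreducible over every field factor of $B$, or $B$ is a field into which $E$ embeds. In the second case the embedding is unique and $\omega\circ N_{B/E}\ne1$.
\end{lemma}

\begin{proof}
Suppose that $\sigma$ is reducible over a factor $B_1$. Then $B_1$ contains $K^{C'}$ for a cyclic subgroup $C'$ of $\Gamma$. If $\Gamma=A_4$, then $B$ has four places above $u'$, while $K^{C'}$ has $[\Gamma:C']\ge4$. So $B=B_1$ and $|C'|=3$. In the dihedral case $B$ is a field of odd degree, so $|C'|=2$. In both cases $E$ embeds in $B$.

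The image of $\Gal(\bar F/B)$ in $C$ has index dividing $k$, so it is all of $C$. This gives the last two assertions.
\end{proof}

\subsection{Extracting the constant term}
By the lemma, the classes of the second kind correspond bijectively to $H(F)$-classes of elements $X\in H(F)$ for which $F[X]$ is a field of degree $N$. For such $X$ put
\[
J_X(s)=\int_{G(\A)}f(gXg^{-1})\,\varphi^+(gx_X)\,\kappa(\det g)\,|\det g|^s\,dg\qquad(\Re s>1).
\]
The inner integral over $\A_B^\times$ is a Tate integral for $\omega\circ N_{B/E}$. It is entire and of moderate growth in $g$, and $f$ decreases rapidly on the closed orbit of $X$. So $J_X(s)$ is entire. Define
\[
\cC(f,\varphi)=\sum_X\epsilon(X)J_X(1).
\]

\begin{proposition}\label{prop:const}
Let $f$ be a finite sum of pure tensors satisfying \textup{(a)} and \textup{(b)}. Then $\cC(f,\varphi)$ converges absolutely. If $K_f=0$, then $\cC(f,\varphi)=0$.
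\end{proposition}

\begin{proof}
For $a\in\A^\times$ with $a_u=1$, put $\varphi^a(x,y)=\varphi(x,ay)$ and $\hat\varphi_a(x,y)=\hat\varphi(a^{-1}x,y)$. The Fourier transform of $\varphi^a$ is $|a|^{-N}\hat\varphi_a$. By (a), $\varphi^a$ vanishes where $x=0$ or $y=0$.

Apply Lemma~\ref{lem:voronoi}(1) or Lemma~\ref{lem:poisson} inside \eqref{eq:fibre}, according to Lemma~\ref{lem:dichotomy}. The hypotheses of Lemma~\ref{lem:poisson} hold by \eqref{eq:norm}. We get
\begin{equation}\label{eq:three}
|a|^N\Theta_X(f\otimes\varphi^a)=\Theta_X(f\otimes\hat\varphi_a)+\cC_X^++\kappa(a)^N\cC_X^-.
\end{equation}
Here $\cC_X^\pm$ are independent of $a$, and they vanish for $X$ of the first kind. For $X$ of the second kind $\cC_X^+=\epsilon(X)J_X(1)$, because $\int\varphi(gx,yg^{-1})\,dy=|\det g|\,\varphi^+(gx)$.

Let $v$ lie below a special place. Then $\kappa_v$ has order $|C|$, which is prime to $N$. So $\kappa(a)^N$ takes at least two values. By \eqref{eq:three} and Lemma~\ref{lem:conv}, both $\sum_X\cC_X^+$ and $\sum_X\cC_X^-$ converge absolutely.

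Suppose that $K_f=0$, and sum \eqref{eq:three} over $X$. The left side vanishes by Proposition~\ref{prop:vanish}. Multiply $a$ at the archimedean places by a positive real number tending to zero. This leaves $\kappa(a)$ unchanged. The term $\Theta_N(f\otimes\hat\varphi_a)$ tends to zero by dominated convergence, since $x\ne0$ on regular orbits. Hence $\sum_X\cC_X^++\kappa(a)^N\sum_X\cC_X^-=0$ for all $a$, and both sums vanish.
\end{proof}

\section{Comparison with the trace formula over \texorpdfstring{$E$}{E}}\label{sec:compare}

\subsection{Local automorphic induction}
For $w\mid v$ put $V_w=E_w^k$, $G_w=\GL_{F_v}(V_w)$ and $H_w=\GL_k(E_w)$. Let $w$ be ordinary. Then $E_w/F_v$ is unramified, and its degree $m_v$ is odd or equal to $2$. For $X\in H_w$ with distinct eigenvalues on $V_w$, let $T_w$ be its centralizer and $P_X$ its characteristic polynomial over $E_w$. Put
\[
s_w(X)=(-1)^{\val\Res(P_X,\bar P_X)}\ \text{ if } m_v=2,\qquad s_w(X)=1\ \text{ otherwise}.
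\]
Here $\Res$ is the resultant. Write $D_{G/H}(X)=\det(1-\operatorname{Ad}X\mid\mathfrak g/\mathfrak h)$, and similarly for other pairs. We use two known facts, which are trivial when $m_v=1$.

First, every $f\in C_c^\infty(G_w)$ has a transfer $f^H\in C_c^\infty(H_w)$ such that
\begin{equation}\label{eq:transfer}
|D_{G_w/H_w}(X)|^{1/2}s_w(X)\int_{G_w/T_w}f(gXg^{-1})\kappa_v(\det g)\,dg=\int_{H_w/T_w}f^H(hXh^{-1})\,dh.
\end{equation}
At almost all places the unit of the spherical Hecke algebra transfers to the unit \cite{Wa91,Wa97}.

Second, let $\tau_w$ be generic and unitary, and let $\Pi_w$ be the representation of $G_w$ with the induced parameter. There is an isomorphism $A_w$ between $\Pi_w$ and its twist by $\kappa_v$ such that
\begin{equation}\label{eq:char}
\Tr\tau_w(f^H)=\Tr\bigl(\Pi_w(f)A_w\bigr)
\end{equation}
for all $f$; see \cite{HH,He01}.

For special $w$ we have $G_w=H_w$, and we put $f^H=f$.

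\subsection{Local comparison}
Fix $v$. Let $V'$ be the sum of the ordinary $V_w$. Let $V_0$ be the special $V_w$, or zero if there is none. Put $M=\prod_wG_w$, and let $P=MU$ be a parabolic subgroup of $G(F_v)$ that stabilizes $V'$. Let $\bK$ be a maximal compact subgroup adapted to $M$. For $r\in\bK$, $Y\in M$ and $z\in V_0$ put
\[
f_r(Y)=\delta_P(Y)^{1/2}\int_Uf_v(rYnr^{-1})\,dn,\qquad \varphi_r(z)=\int_{V'}\varphi_v^+(r(z+z'))\,dz'.
\]
Choose $\alpha\in\cS(V')$ with integral one, equal to the characteristic function of the standard lattice at almost all $v$. Define a function on $H(F_v)\times V(F_v)$ by
\[
\Psi_v(Y,z+z')=\alpha(z')\int_{\bK}f_r^H(Y)\,\varphi_r(z)\,dr.
\]
Then $\Psi=\bigotimes_v\Psi_v$ is a finite sum of products of Schwartz functions on $H(\A)$ and on $\A_E^k$. Put
\[
J_X^H(s)=\int_{H(\A)}\Psi(hXh^{-1},hx_X)\,\omega(\det h)\,|\det h|_E^s\,dh.
\]
The local factors of $J_X(s)$ and $J_X^H(s)$ converge for $\Re s>0$. At almost all places both equal the local factor of $L(s,\omega\circ N_{B/E})$.

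\begin{lemma}\label{lem:local}
Put $s_v=\prod_ws_w$, the product over ordinary $w\mid v$. Then
\[
J_{X,v}^H(1)=|D_{G/H}(X)|_v^{1/2}\,s_v(X)\,J_{X,v}(1).
\]
\end{lemma}

\begin{proof}
Write $x_X=x_0+x'$ with $x_0\in V_0$ and $x'\in V'$. Let $T'$ be the product of the ordinary $T_w$. The character $\kappa_v\circ\det$ is trivial on $T'$. Normalize its Haar measure so that $t\mapsto tx'$ carries $|\det t|\,dt$ to $dz'$. Integrating over $T'$ first gives
\[
J_{X,v}(1)=\int_{G(F_v)/T'}f_v(gXg^{-1})\,\kappa_v(\det g)\,|\det g|\int_{V'}\varphi_v^+(g(x_0+z'))\,dz'\,dg.
\]
Write $g=rnm$ with $r\in\bK$, $n\in U$ and $m\in M$, and let $m_0$ be the component of $m$ on $V_0$. The inner integral, multiplied by $|\det g|$, equals $|\det m_0|\,\varphi_r(m_0x_0)$. The usual change of variables in $U$ now gives
\[
J_{X,v}(1)=|D_{G/M}(X)|^{-1/2}\int_{\bK}\int_{M/T'}f_r(mXm^{-1})\,\varphi_r(m_0x_0)\,\kappa_v(\det m)\,|\det m_0|\,dm\,dr.
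\]
In the same way
\[
J_{X,v}^H(1)=\int_{\bK}\int_{H(F_v)/T'}f_r^H(hXh^{-1})\,\varphi_r(h_0x_0)\,\kappa_v(\det h_0)\,|\det h_0|\,dh\,dr.
\]
Here we use that $\omega_w$ is trivial for ordinary $w$ and equals $\kappa_v$ for special $w$. Apply \eqref{eq:transfer} in each ordinary factor.
\end{proof}

\subsection{The global factor}
The characters $\chi_i$ have no product formula, so the next lemma needs a proof.

\begin{lemma}\label{lem:global}
Both $\epsilon(X)$ and $\prod_vs_v(X)$ are independent of $X$.
\end{lemma}

\begin{proof}
Let $\Delta^\pm\in F^\times$ be evaluated at $(X,1,1)$. Since $\chi_1\chi_2$ is trivial on $F^\times$, we have $\epsilon(X)=\chi_2(\Delta^-/\Delta^+)$. The product $\Delta^+\Delta^-$ is the discriminant of the basis $1,X,\dots,X^{N-1}$ of $B$. Hence $\Delta^-/\Delta^+$ is the discriminant of the standard $F$-basis of $V\simeq B$. By transitivity of discriminants it equals $\disc(E/F)^kN_{E/F}(\disc(B/E))$, taken in the standard bases. By \eqref{eq:norm}, $\chi_2$ is trivial on $N_{E/F}(E^\times)$. So $\epsilon(X)=\chi_2(\disc(E/F))^k$.

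Let $L'$ and $L$ be the \'etale algebras attached to the Galois sets of ordered and unordered pairs of distinct embeddings of $E$. Then $L'/L$ is quadratic and everywhere unramified. Its inert places correspond to the ordinary $w$ with $m_v=2$. The resultants of pairs of conjugates of $P_X$ define an element $\rho\in L'^\times$ with $\bar\rho=(-1)^k\rho$. Fix $j\in L'^\times$ with $\bar j=-j$. Then $\rho j^k\in L^\times$. By the product formula for the quadratic character of $L'/L$, the valuations of $\rho j^k$ at the inert places have even sum. So $\prod_vs_v(X)$ depends only on $j$ and $k$.
\end{proof}

Since $D_{G/H}(X)\in F^\times$, the last two lemmas show that $\cC(f,\varphi)$ is a fixed nonzero multiple of $\sum_XJ_X^H(1)$.

\subsection{The spectral expansion}
For cuspidal $\tau$ on $\GL_k(\A_E)$ put $\tau_t=\tau\otimes|\det|_E^{it}$.

\begin{proposition}\label{prop:spectral}
If $f$ satisfies \textup{(b)} and \textup{(c)}, there is an absolutely convergent expansion
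\[
\cC(f,\varphi)=\sum_\tau\int_\R\ell_{\tau_t}(f,\varphi)\,dt,
\]
where $\tau$ runs over the cuspidal representations of $\GL_k(\A_E)$ modulo these twists. Each $\ell_{\tau_t}(f,\varphi)$ is continuous in $t$. For every large finite set $S$,
\begin{equation}\label{eq:ell}
\ell_\tau(f,\varphi)=c_{\tau,S}\prod_{v\in S}\Tr\bigl(I(\tau)_v(f_v)\,A_{\tau,v}(\varphi_v)\bigr),\qquad c_{\tau,S}\ne0.
\end{equation}
The operator $A_{\tau,v}(\varphi_v)$ is nonzero for suitable $\varphi_v$. If no place above $v$ is special, it is $\int\varphi_v$ times the operator induced from $\bigotimes_wA_w$. It is a scalar when $v$ splits completely.
\end{proposition}

\begin{proof}
By (b), we may choose $\Psi_{u'}$ supported on elliptic elements of $H(F_{u'})$ with distinct eigenvalues on $V$. Then every $X\in H(F)$ whose class meets the support of $\Psi$ generates a field of degree $N$.

It suffices to treat one summand $f^H\otimes\varphi^H$ of $\Psi$. Consider the mirabolic Eisenstein series
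\[
\mathcal E(h,s)=\int_{E^\times\backslash\A_E^\times}\sum_{\xi\in E^k\setminus\{0\}}\varphi^H(z^{-1}h^{-1}\xi)\,\omega(\det zh)^{-1}\,|\det zh|_E^{-s}\,d^\times z.
\]
It is entire, because $\omega^k\ne1$, and it has moderate growth. Only elliptic elements occur in $K_{f^H}(h,h)$, so the sum of the absolute values of its terms decreases rapidly modulo the centre. The group $B^\times$ acts simply transitively on $E^k\setminus\{0\}$. Unfolding class by class for $\Re s>1$, and then continuing analytically, we get
\begin{equation}\label{eq:JZ}
\sum_XJ_X^H(1)=\int_{\A_E^\times H(F)\backslash H(\A)}K_{f^H}(h,h)\,\mathcal E(h,1)\,dh.
\end{equation}

By (c), the component of $f^H$ at $u''$ lies in a sum of supercuspidal Bernstein components. So $K_{f^H}$ is cuspidal. Its spectral expansion converges in the space of rapidly decreasing functions and may be inserted in \eqref{eq:JZ}. Each term is a Rankin--Selberg integral for $L(s,\tau\times\tau^\vee\otimes\omega)$ at $s=1$, and it factors into local integrals \cite{JS}. The partial $L$-function is finite at $s=1$, since $\omega^k\ne1$ forces $\tau\not\simeq\tau\otimes\omega$. It is nonzero there by \cite{Sh}.

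The local integrals converge at $s=1$. At an ordinary $w$, the local integral is $\int\varphi_w^H$ times an invariant inner product, because mirabolic-invariant pairings of $\tau_w$ with its dual are $H_w$-invariant. At a special $w$, it is a sesquilinear form on $\tau_w$. This form is given by an operator $A_0(\varphi_w^H)$, which is nonzero for suitable $\varphi_w^H$. If there is no special place above $v$, let $A_0(\varphi_r)$ be the number $\varphi_r$.

By \eqref{eq:char}, the factor at $v$ is therefore
\[
\int_{\bK}\Tr\Bigl(\bigl(\textstyle\bigotimes_w\Pi_w\bigr)(f_r)\cdot\bigl(A_0(\varphi_r)\otimes\textstyle\bigotimes_{w\ \mathrm{ordinary}}A_w\bigr)\Bigr)\,dr,
\]
where $\Pi_w=\tau_w$ for special $w$. Now $I(\tau)_v$ is induced from $\bigotimes_w\Pi_w$. Realize it on functions on $\bK$. The integral is then $\Tr(I(\tau)_v(f_v)A_{\tau,v}(\varphi_v))$, where $A_{\tau,v}(\varphi_v)$ acts pointwise through the operators $A_0(\varphi_r)\otimes\bigotimes_wA_w$. The stated properties follow.
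\end{proof}

\section{Induction under local conditions}\label{sec:induce}

\begin{definition}\label{def:generic}
A \emph{local condition} in rank $k$ over a number field $L$ is a pair $(S,z)$. Here $S$ is a finite set of finite places, and $z\ne0$ is an element of the Bernstein centre of $\GL_k(L_S)$ that is supported on supercuspidal components at some place of $S$. A cuspidal representation $\tau$ \emph{satisfies} it if $z(\tau_S)\ne0$.

Induction along $E/F$ holds \emph{generically in rank $k$} if there are local conditions over $E$, avoiding any prescribed finite set of places, such that $I(\tau)$ is cuspidal automorphic for all $\tau$ satisfying them. The corresponding notion for base change is defined in the same way.
\end{definition}

We need the following theorem of Beuzart-Plessis, Liu, Zhang and Zhu \cite[Theorem~1.1 and \S3]{BLZZ}. Let $\Pi$ be an irreducible admissible representation of $G(\A)$ with unitary automorphic central character $\omega_\Pi$. Suppose that $\Pi$ is not nearly equivalent to a constituent of a representation induced from a cuspidal representation of a proper Levi subgroup, twists being allowed. Then, at any fixed level, there is a multiplier $f\mapsto\mu\star f$ of the Schwartz algebra with two properties. First, $\Pi(\mu\star f)=\Pi(f)$. Second, $\mu\star f$ maps $L^2(G(F)\backslash G(\A),\omega_\Pi)$ into the sum of the cuspidal representations nearly equivalent to $\Pi$.

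The multiplier is built from archimedean multipliers and from spherical Hecke operators at places outside any given finite set. It acts by a scalar on each irreducible representation. The theorem does not assume that $\Pi$ is automorphic.

\begin{theorem}\label{thm:generic}
In the situation of Section~\ref{sec:const}, induction along $E/F$ holds generically in every rank $k\ge2$ prime to $|C|$.
\end{theorem}

\begin{proof}
\emph{Step 1: the local conditions.} Since $\X_N^\circ$ is dense, it contains a point $(X_0,x_0,y_0)$ with $X_0$ split over $F_u$. Let $\varphi_u$ be the characteristic function of a small neighbourhood of $(x_0,y_0)$. Let $f_u$ be $\psi_u(\lambda\Tr X)$ times the characteristic function of a small neighbourhood of $X_0$. For large $\lambda$, condition (a) holds by Lemma~\ref{lem:good}.

The orbital integral of $f_u$ at $X_0$ is nonzero. So the trace of $f_u$ is not identically zero on the representations induced from some Bernstein component of principal series of $H(F_u)$. On that component the trace is a regular function. Multiply it by a nonzero regular function vanishing at the reducible points, and call the product $z_u$. If $z_u(\tau_u)\ne0$, the factor of \eqref{eq:ell} at $u$ is nonzero.

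At each place of $E$ above $u'$ or $u''$, we require $\tau$ to lie in a fixed supercuspidal component. Above $u''$ we take these components pairwise distinct. The factor of \eqref{eq:ell} at $u''$ is then nonzero for some $f_{u''}$ satisfying (c).

Consider the elements allowed in (b). On them, the twisted character of $I(\tau)_{u'}$ is a nowhere vanishing function times the sum of the characters of the conjugates of $\tau_{u'}$ under the normalizer of $H(F_{u'})$. This sum is not identically zero, by the orthogonality relations on the elliptic set. So the factor at $u'$ is nonzero for some $f_{u'}$ satisfying (b).

Let $\tau$ satisfy these conditions, and put $\Pi=I(\tau)$.

\emph{Step 2: consequences of cyclic base change.} The base change $\tau_K$ of \cite{AC} is cuspidal. Its conjugates $\tau_K^\gamma$, for $\gamma\in\Gamma/C$, are pairwise distinct, as one sees above $u''$. The Satake parameters of $\Pi$, restricted to $K$, are those of $\boxplus_\gamma\tau_K^\gamma$.

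Any isobaric representation nearly equivalent to $\Pi$ is therefore cuspidal. Indeed, the base change to $K$ of each of its summands is $\Gamma$-invariant, while $\Gamma$ permutes the $\tau_K^\gamma$ transitively. So the theorem quoted above applies to $\Pi$.

Suppose that $\tau'$ is cuspidal and that $I(\tau')$ is nearly equivalent to $\Pi$. Then $\tau'_K$ is one of the $\tau_K^\gamma$. It is $C$-invariant and $C$ is its own normalizer, so $\tau'_K=\tau_K$. Thus $\tau'=\tau\otimes\omega^j$ for some $j$. At a place $v$ below a special place, the central characters of $I(\tau')_v$ and $\Pi_v$ differ by $\kappa_v^{jN}$. As $N$ is prime to $|C|$, we conclude that $\tau'=\tau$.

\emph{Step 3: a test function with zero kernel.} We claim that some cuspidal representation $\Pi_1$ agrees with $\Pi$ at all places other than $u,u',u''$. Suppose not. By strong multiplicity one, at most one cuspidal $\Pi_1$ is nearly equivalent to $\Pi$. If it exists, it differs from $\Pi$ at a place $v\notin\{u,u',u''\}$.

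By Step 1 and \eqref{eq:ell}, there are $f$ and $\varphi$ satisfying (a)--(c) with $\ell_\tau(f,\varphi)\ne0$. If $\Pi_1$ exists, we can also arrange that $\Pi_{1,v}(f_v)=0$, since $\Pi_v$ and $\Pi_{1,v}$ are irreducible and inequivalent. Replace $f$ by $\mu\star f$, without changing it at $u,u',u''$. Then $\Pi(f)$ is unchanged, and $f$ acts by zero on $L^2(G(F)\backslash G(\A),\omega_\Pi)$.

It remains to deal with the other central characters. Choose $\beta\in C_c^\infty(\R_{>0})$, nonzero and nonnegative. Choose a nonnegative smooth function $\alpha$ on $\A^\times/\R_{>0}$, of compact support, with $\sum_{\xi\in F^\times}\alpha(\xi z)=1$. By weak approximation we may assume that $z_u$ is very close to $1$ on the support of $\alpha$. Put
\[
f'(g)=\beta(|\det g|)\int_{\A^\times}f(zg)\,\omega_\Pi(z)\,\alpha(z)\,d^\times z.
\]
This is a finite sum of pure Schwartz tensors satisfying (a)--(c). The kernel $K_{f'}(g,g')$ is $\beta(|\det g^{-1}g'|)$ times the kernel of $f$ on $L^2(G(F)\backslash G(\A),\omega_\Pi)$, so it is zero. Also $\Pi(f')$ is a nonzero multiple of $\Pi(f)$. Hence $\ell_\tau(f',\varphi)\ne0$.

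\emph{Step 4: separation.} Let $h$ be in the spherical Hecke algebra of $G$ away from a large finite set $S$. Then $K_{h*f'}=0$. Propositions~\ref{prop:const} and~\ref{prop:spectral} give
\[
\sum_{\tau'}\int_\R\hat h\bigl(I(\tau'_t)\bigr)\,\ell_{\tau'_t}(f',\varphi)\,dt=0.
\]
The left side is the integral of the Satake transform $\hat h$ against a finite complex measure on the compact space of unitary Satake parameters away from $S$. By the Stone--Weierstrass theorem this measure is zero.

By Step 2, the parameter of $I(\tau_t)$ comes only from $\tau_t$. So $\ell_{\tau_t}(f',\varphi)=0$ for almost all $t$, and by continuity for $t=0$. This contradicts Step 3 and proves the claim.

Finally, impose the conditions of Step 1 for two disjoint triples $(u,u',u'')$. By Chebotarev's theorem they can be chosen outside any finite set. The two cuspidal representations obtained coincide, so they agree with $\Pi$ at every place.
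\end{proof}

\section{A converse theorem with local conditions}\label{sec:converse}

The following is a variant of the converse theorems of Cogdell and Piatetski-Shapiro \cite{CPS}, and we follow their method.

\begin{proposition}\label{prop:converse}
Let $L$ be a number field, $n\ge3$, and $(S,z)$ a local condition in rank $n-1$. Let $\Pi$ be an irreducible admissible representation of $\GL_n(\A_L)$ with generic unitary local components and automorphic central character. Suppose that, for every cuspidal $\tau$ satisfying the condition, $L(s,\Pi\times\tau)$ and $L(s,\Pi^\vee\times\tau^\vee)$ are entire, are bounded in vertical strips, and satisfy the standard functional equation. Then some automorphic representation agrees with $\Pi$ outside $S$.
\end{proposition}

\begin{proof}
To $\xi\in\Pi$, \cite{CPS} attaches two Fourier series $U_\xi$ and $V_\xi$ on $\GL_n(\A_L)$, both of moderate growth. The first is invariant under the rational points of the parabolic subgroup of type $(n-1,1)$. The second is invariant under those of the opposite one.

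Let $\phi$ be a cusp form in a representation $\tau$ of $\GL_{n-1}(\A_L)$. The integrals of $U_\xi$ and $V_\xi$ against $\phi\,|\det|^{s-1/2}$ converge in a right and in a left half-plane. If the $L$-functions of $\Pi\times\tau$ have the stated properties, then the two integrals continue to the same entire function, bounded in vertical strips.

Let $z'$ be the image of $z$ under $g\mapsto g^{-1}$. It acts on the restriction of $\Pi_S$ to $\GL_{n-1}(L_S)$. The Kirillov model contains all Whittaker functions of compact support modulo the unipotent subgroup, and $z'$ does not annihilate them all. So there is a vector $\xi_S$ in the image of $z'$ whose Whittaker function is nonzero at the identity.

Let $\xi=\xi_S\otimes\xi^S$, with $\xi^S$ arbitrary. The restrictions of $U_\xi$ and $V_\xi$ to $\GL_{n-1}(\A_L)$ are cuspidal, by the support of $z$. If $z$ vanishes on all twists $\tau\otimes|\det|^s$, both integrals against $\phi$ are zero. Otherwise a unitary twist of $\tau$ satisfies the condition, and the two integrals agree. By Mellin inversion, $U_\xi-V_\xi$ is orthogonal to all cusp forms on each fibre of $|\det|$. Hence it vanishes on $\GL_{n-1}(\A_L)$.

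Let $\bK_S$ be a proper principal congruence subgroup fixing $\xi_S$. Since $\xi^S$ is arbitrary, $U_\xi=V_\xi$ on $\bK_S\times\GL_n(\A_L^S)$. By the Iwahori factorization, $\GL_n(L)\cap\bK_S$ is generated by its intersections with the two parabolic subgroups. So the restriction of $U_\xi$ is left invariant under $\GL_n(L)\cap\bK_S$. By weak approximation it extends uniquely to a function on $\GL_n(L)\backslash\GL_n(\A_L)$.

For $\xi$ finite under a maximal compact subgroup at infinity, the extension is an automorphic form. Its Whittaker coefficient at the identity is $W_\xi(1)$, which is nonzero for suitable $\xi^S$. The representation it generates is $\Pi^S$-isotypic under $\GL_n(\A_L^S)$. Take an irreducible subquotient.
\end{proof}

\begin{proposition}\label{prop:swap}
Let $E/F$ be any finite extension, and suppose that induction holds generically in infinitely many ranks. Let $\pi$ be cuspidal over $F$. Then some isobaric representation agrees with $\pi_E$ at all finite places where $\pi_E$ is unramified. If $\pi_E$ has a supercuspidal component, then $\pi_E$ itself is cuspidal automorphic.

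The same holds with base change and induction interchanged.
\end{proposition}

\begin{proof}
Let $\Pi=\pi_E$ have rank $r$. Choose an available rank $k>r$, and a local condition $(S,z)$ in that rank. Let $\nu$ be a sum of $k+1-r$ characters of the form $|\cdot|^{it}$. For $\tau$ satisfying the condition, \eqref{eq:adj} gives
\[
L(s,(\Pi\boxplus\nu)\times\tau)=L(s,\pi\times I(\tau))\,L(s,\nu\times\tau).
\]
The factors on the right are Rankin--Selberg $L$-functions of cuspidal representations of different ranks. So Proposition~\ref{prop:converse} applies, and gives an automorphic $\Pi'$ agreeing with $\Pi\boxplus\nu$ outside $S$.

By \cite{L79}, $\Pi'$ is a constituent of a representation induced from twists of cuspidal ones. Let $\Pi''(\nu)$ be their isobaric sum. If $\nu'$ is a second choice, disjoint from $\nu$, then $\Pi''(\nu)\boxplus\nu'=\Pi''(\nu')\boxplus\nu$. Hence $\Pi''(\nu)=\Pi_0\boxplus\nu$, with $\Pi_0$ isobaric of rank $r$ and independent of all choices.

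Let $w\notin S$ be finite. If $\Pi_w$ is unramified, then $\Pi'_w$ is spherical. So all the inducing data are unramified at $w$, and $\Pi_{0,w}\simeq\Pi_w$. If $\Pi_w$ is supercuspidal, comparison of supercuspidal supports shows that $\Pi_0$ is cuspidal. It is unitary, by its central character. The representation induced from $\Pi_0$ and $\nu$ is then irreducible, so it equals $\Pi'$. Thus $\Pi_0$ agrees with $\Pi$ everywhere outside $S$.

Since $S$ can avoid any given places, the first part follows. For the second, take $\Pi=I(\tau)$ and use \eqref{eq:adj} in the same way.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

If $E/F$ is a tower of cyclic extensions, Theorem~\ref{thm:main} follows from \cite{AC,He12}. So we may assume that the Galois group $\Gamma$ of the Galois closure $K$ is $A_4$, $S_4$, or dihedral of order $2d$ with $d$ odd.

Embed $\Gamma$ in $\mathrm{PGL}_2(\C)$. By Tate's theorem \cite[\S6]{Se}, the resulting projective representation of $\Gal(\bar F/F)$ lifts to a representation $\sigma$ with finite image. If $\Gamma=S_4$, choose in the same way a lift $\sigma'$ for its quotient $S_3$. Let $K'$ be the field cut out by $\sigma$, together with $\sigma'$ when it is present.

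\begin{proposition}\label{prop:unram}
Theorem~\ref{thm:main} holds if $F$ is totally complex and $K'/F$ is unramified.
\end{proposition}

\begin{proof}
Suppose first that $\Gamma\ne S_4$. Theorem~\ref{thm:generic} and Proposition~\ref{prop:swap} give part (1). They also show that $\pi_E$ is cuspidal automorphic whenever $\pi$ is supercuspidal at a place that splits completely in $E$. So base change holds generically in every rank $n\ge2$. The second half of Proposition~\ref{prop:swap} gives part (2).

Now let $\Gamma=S_4$. Let $F_2$ and $F_3$ be a quadratic and a cubic subfield of $K$, and put $E_i=EF_i$. The first case applies to $E_2/F_2$ and to $E_3/E$ by means of $\sigma$, and to $F_3/F$ by means of $\sigma'$. Also $E_3/F_3$ is a tower of quadratic extensions.

Let $\pi$ have rank $n\ge2$ and be supercuspidal at a place that splits completely in $K$. Passing through $F_2$ and through $F_3$, we see that $\pi_{E_2}$ and $\pi_{E_3}$ are cuspidal automorphic. The first is invariant under $\Gal(E_2/E)$, so by \cite{AC} it is the base change of a cuspidal $\Pi$ over $E$. By the first case, $\Pi_{E_3}$ is cuspidal automorphic too.

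The representations $\Pi_{E_3}$ and $\pi_{E_3}$ have the same base change to $K$. So they differ by a power of the quadratic character of $K/E_3$. This character is the base change of that of $E_2/E$. After twisting $\Pi$, we therefore have both $\Pi_{E_2}=\pi_{E_2}$ and $\Pi_{E_3}=\pi_{E_3}$. The decomposition groups in $\Gal(K/E)\simeq S_3$ are cyclic, so every place of $E$ has a place of degree one above it in $E_2$ or in $E_3$. Hence $\Pi=\pi_E$.

Thus base change holds generically in every rank $n\ge2$, and Proposition~\ref{prop:swap} gives part (2). Next take a place $v$ inert in $E$, and a supercuspidal Bernstein component over $E_v$ whose four Galois conjugates are distinct. If $\tau_v$ lies in this component, then $I(\tau)_v$ is supercuspidal, so $I(\tau)$ is cuspidal automorphic. Thus induction holds generically as well, and Proposition~\ref{prop:swap} gives part (1).
\end{proof}

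To remove the hypotheses we use Ramakrishnan's descent criterion \cite{Ra}. Let $L_j/L$ be an infinite family of cyclic extensions of the same prime degree. Let $\Pi_j$ be isobaric representations of $\GL_n(\A_{L_j})$ whose base changes agree on every compositum $L_iL_j$. Then there is an isobaric representation over $L$ whose base change to $L_j$ is $\Pi_j$ for all but finitely many $j$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call a place of $F$ \emph{bad} if it is real or ramifies in $K'$. We first prove the theorem with agreement required only at finite places that are not bad.

Local Galois groups are solvable. So there are primes $p_1,\dots,p_l$ such that each bad place $v$ has a tower $F_v=L_0\subset\dots\subset L_l$ with the following properties. Each step $L_i/L_{i-1}$ is trivial or cyclic of degree $p_i$. The top field contains the completion of $K'$ if $v$ is finite, and equals $\C$ if $v$ is real. We use induction on $l$. The case $l=0$ is Proposition~\ref{prop:unram}.

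Let $l>0$. By the Grunwald--Wang theorem there are infinitely many cyclic extensions $F_j/F$ of degree $p_1$, linearly disjoint from $K'$, with completion $L_1$ at each bad place. We can also arrange that every other finite place splits in all but finitely many $F_j$. The inductive hypothesis applies to $EF_j/F_j$.

Given $\pi$, apply it to the cuspidal summands of the cyclic base change of $\pi$ to $F_j$. We obtain isobaric representations over the fields $EF_j$. They agree on the composita, because their Satake parameters do. So all but finitely many of them come from one isobaric $\Pi$ over $E$. Let $v$ be a finite place that is not bad and at which $\pi$ is unramified. Choosing a large $j$ for which $v$ splits in $F_j$, we see that $\Pi$ agrees with $\pi_E$ above $v$. Part (2) follows in the same way, by descending from the $F_j$ to $F$.

Finally, let $v$ be any finite place unramified in $E$, hence in $K$. After twisting $\sigma$ and $\sigma'$ by characters of finite order, $v$ is not bad. The isobaric lifts do not depend on the choice of $\sigma$ and $\sigma'$, so they are correct at $v$ as well.
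\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:artin}]
The condition on $\Gamma=\Gal(K/F)$ passes to subgroups. A maximal subgroup of a solvable group complements a chief factor. Its index is the order of that factor, and it is normal if the factor is central. So every subgroup of $\Gamma$ is reached by a chain in which each step is normal of prime index or has index at most four. By Theorem~\ref{thm:main} and \cite{AC}, every representation of $\Gamma$ induced from a character of a subgroup is automorphic.

Let $\rho$ be irreducible. By Brauer's theorem, its Frobenius classes at almost all places are those of a virtual sum $\sum_jm_j\pi_j$ of distinct cuspidal representations. The $\pi_j$ are unitary, since their Satake parameters are roots of unity. The partial $L$-function of $\rho\otimes\rho^\vee$ has a simple pole at $s=1$. By \cite{JS,Sh}, the order of this pole is $\sum_jm_j^2$. So there is a single term, and its coefficient is $+1$ by comparison of degrees.
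\end{proof}

\end{document}
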